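\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Absolutely Continuous Floquet Spectrum and Energy Growth for Generically Forced Harmonic Oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that in every dimension $n\ge2$ a generic bounded resonant potential with radial limits at infinity destabilizes the harmonic oscillator: the Floquet operator has an arc of absolutely continuous spectrum, and the energy of generic solutions grows linearly in time. The potential may have any size, and the same holds for pseudodifferential perturbations of order zero. The absolutely continuous spectrum comes from a classical criterion, the existence of a trapping region for the averaged flow at infinity.
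\end{abstract}

\section{Introduction and statement of the results}

A harmonic oscillator driven at its own frequency by a uniform force has purely absolutely continuous Floquet spectrum \cite{HLS}. Graffi and Yajima \cite{GY} proved that this remains true after a nonlinear correction, as long as the uniform force dominates it. Here we prove that no dominant force is needed to create absolutely continuous spectrum. A generic bounded resonant potential creates it, together with the fastest possible growth of the energy. Consider
\begin{equation}\label{eq}
i\frac{\pa u}{\pa t}=H_0u+V(t)u,\qquad H_0=\frac12(-\Delta+x^2-n),\qquad x\in\R^n,\ \ n\ge2,
\end{equation}
where $V(t)=W(t,x)+v^w(t,x,D)$ is the sum of a potential and a Weyl pseudodifferential operator. Write $z=(x,\xi)$ and fix $0<\delta\le1$. We assume that $W(t,x)$ and $v(t,z)$ are real, smooth and $2\pi$-periodic in $t$. We also assume that there are functions $W_\infty$, $v_\infty$, smooth and homogeneous of degree zero in $x\ne0$ and $z\neq0$ respectively, such that
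\begin{equation}\label{ass}
|\pa_t^j\pa_x^\alpha(W-W_\infty)|\le C_{j\alpha}|x|^{-\delta-|\alpha|},\qquad
|\pa_t^j\pa_z^\alpha(v-v_\infty)|\le C_{j\alpha}|z|^{-\delta-|\alpha|}
\end{equation}
for $|x|\ge1$ and $|z|\ge1$ respectively. Let $\mathcal P$ be the space of potentials ($v=0$) and $\mathcal Q$ the space of pseudodifferential perturbations ($W=0$). Their seminorms are the best constants in \eqref{ass} and the $C^k$ norms, on compact sets, of the functions and of their limits.

Let $\mathcal H^s$ be the space with norm $\|u\|_s=\|(1+H_0)^{s/2}u\|$. Since $V(t)$ is bounded on each $\mathcal H^s$, so is the unitary propagator $U(t,t')$ of \eqref{eq}. The Floquet operator is $U=U(2\pi,0)$. We call $V$ {\it unstable} if both of the following hold:
\begin{itemize}
\item[(a)] $\sigma_{ac}(U)$ contains an arc.
\item[(b)] There is a proper closed subspace $\mathcal N\subset L^2(\R^n)$ such that for every $s>0$ and every $u\in\mathcal H^s\setminus\mathcal N$ there is $C>0$ with
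\[
C^{-1}t^{s/2}\le\|U(t,0)u\|_s\le Ct^{s/2},\qquad t\ge1 .
\]
\end{itemize}
The upper bound holds for all $V$ and all $u\in\mathcal H^s$, so the rate in (b) is maximal. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$.

\noindent{\rm(1)} For every $V$ as above, the perturbation
\[
V(t)+\frac{(f_1\cos t+f_2\sin t)\cdot x}{\sqrt{1+x^2}}
\]
is unstable for all $f=(f_1,f_2)\in\R^{2n}$ outside a closed set of measure zero.

\noindent{\rm(2)} The unstable perturbations contain an open dense subset of $\mathcal P$ and an open dense subset of $\mathcal Q$.

\noindent{\rm(3)} The assertion on $\mathcal Q$ remains true for $H_0=\frac12\sum_j\nu_j(-\pa_j^2+x_j^2-1)$ with any positive rational $\nu_j$.
\end{theorem}

This rests on two criteria which involve only the classical system.Let $\Phi_tz=(x\cos t+\xi\sin t,\,-x\sin t+\xi\cos t)$ be the oscillator flow, and set
\begin{equation}\label{h}
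h(z)=\frac1{2\pi}\int_0^{2\pi}\big(W_\infty(t,x\cos t+\xi\sin t)+v_\infty(t,\Phi_tz)\big)\,dt .
\end{equation}
Let $\Omega$ be the set of $z$ with $x,\xi$ linearly independent, so that the orbit of $z$ avoids $x=0$. If $W=0$ we may instead take $\Omega=\R^{2n}\setminus\{0\}$. The function $h$ is homogeneous of degree zero, continuous on the unit sphere $S$ of $\R^{2n}$, and smooth in $\Omega$.

We say that the level $\lambda$ {\it contains a trap} if there are an open cone $\mathcal O\subset\Omega$ and a real $g\in C^\infty(\mathcal O)$, homogeneous of degree zero, with the following properties. The set
\[
\mathcal T=\{z\in\mathcal O\cap S:\ h(z)=\lambda,\ g(z)\ge0\}
\]
is compact, $g$ vanishes somewhere on $\mathcal T$, and the Poisson bracket $\{h,g\}$ is positive at every such point.

\begin{theorem}\label{trap}
If the level $\lambda$ contains a trap, then $e^{-2\pi i\lambda}\in\sigma_{ac}(U)$. Moreover, the absolutely continuous part of $U$ in any arc around this point is not of finite multiplicity.
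\end{theorem}

\begin{theorem}\label{extremum}
If $h|_S$ has a nondegenerate local maximum or minimum in $\Omega$, then $V$ is unstable.
\end{theorem}

\noindent{\bf Remark}\par\noindent
At large amplitude the classical motion is governed, in the rotating frame, by the Hamiltonian $h$, whose trajectories project to $S$. A trap is a region of a level set which the projected trajectories enter and never leave. It was suggested in \cite{GY} that absolute continuity requires all classical orbits to escape. Theorem \ref{trap} shows that a local condition suffices for an absolutely continuous {\it component}. We make no claim about the rest of the spectrum. When $W=0$, a regular level contains a trap whenever the projected flow on it is not chain recurrent \cite{Co,Wi}. In that case, therefore, a singular Floquet spectrum forces chain recurrence on every regular level.

The first unstable perturbation of order zero was constructed by Delort \cite{D}. Maspero \cite{M1,M2} related the growth to Mourre theory and proved that it is generic in $\mathcal Q$ for $n=1$. Langella, Maspero and Rotolo \cite{LMR} proved this for $n=2$, using escape functions for Morse--Smale flows on surfaces \cite{CV}. An escape function on a level set amounts to convexity of that set in Giroux's sense \cite{Gi}. Convexity is generic in the three-sphere, but not in higher dimensions \cite{Ch}. For potentials, Faou and Rapha\"el \cite{FR} obtained logarithmic growth with a specially constructed non-periodic $W$. To our knowledge, Theorem \ref{main} is new in $\mathcal Q$ for $n\ge3$, and in $\mathcal P$ for every $n\geq2$. Our method does not cover potentials with $n=1$. Resonance is essential: for Diophantine forcing frequencies and $V\in\mathcal Q$ the norms are $O(t^\varepsilon)$ for all $\varepsilon>0$ \cite{BGMR}.

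The proof does not use Mourre theory. Theorem \ref{trap} follows from a variant of the Kato--Putnam theorem \cite{RS}, proved by the finite rank approximation familiar from trace estimates for self-commutators \cite{Vo}. The lower bound in (b) is a minimal velocity estimate in the spirit of \cite{HSS}, and the upper bound is of a known kind \cite{MR}. Genericity comes from working next to an extremum of $h$, where a quadratic escape function exists in every dimension.

\vskip12pt\noindent
{\bf Notation} We write $\langle z\rangle=(1+z^2)^{1/2}$ and $\{a,b\}=\pa_\xi a\cdot\pa_xb-\pa_xa\cdot\pa_\xi b$. The spectral measure of $U$ is $E(\cdot)$, and $A\equiv B$ means that $A-B$ is of trace class. The class $\Gamma^m$ consists of the symbols with $|\pa^\alpha a|\le C_\alpha\langle z\rangle^{m-|\alpha|}$. We use the following facts \cite{Ho,Sh}, all uniform on bounded sets of symbols.
\begin{itemize}
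\item For $a\in\Gamma^m$ and $b\in\Gamma^{m'}$, the symbol of $a^wb^w$ has an expansion $ab+\frac1{2i}\{a,b\}+\cdots$. Its $k$-th term lies in $\Gamma^{m+m'-2k}$ and is bilinear in the $k$-th derivatives of $a$ and $b$.
\item If $a\in\Gamma^m$, then $a^w$ maps $\mathcal H^{s+m}$ to $\mathcal H^s$. It is of trace class if $m<-2n$, and it is Hilbert--Schmidt if and only if $a\in L^2$.
\item If $0\le a\in\Gamma^2$, then $a^w\ge-C$ (sharp G\aa rding inequality).
\item $e^{itH_0}a^we^{-itH_0}=(a\circ\Phi_t)^w$ and $e^{-2\pi iH_0}=1$.
\end{itemize}

\section{Proof of the Theorems}

We first compute how $U$ acts on operators localized in $\Omega$. Throughout, $K$ denotes a cone contained in $\Omega$ and closed in $\R^{2n}\setminus\{0\}$. We write $\Gamma^m_K$ for the symbols in $\Gamma^m$ supported in $K\cap\{|z|\ge1\}$. Symbols given by a formula are understood to be cut off near $z=0$; the choice of cutoff is immaterial modulo trace class.

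\begin{proposition}\label{symb}
Let $b\in\Gamma^m_K$.

\noindent{\rm(1)} $Ub^w\equiv(e^{-2\pi ih}b+r)^w$, where $r\in\Gamma_K^{m-\delta}$ and $\supp r\subset\supp b$.

\noindent{\rm(2)} If $b$ is real, then $b^w-Ub^wU^*\equiv(2\pi\{h,b\}+r)^w$, where $r\in\Gamma_K^{m-2-\delta}$ is real and $\supp r\subset\supp\nabla b$.

\noindent In both cases $r$ and the trace class error depend linearly and continuously on $b$.
\end{proposition}

\noindent{\bf Proof}. If $W=0$, put $\tilde v=v$. Otherwise there is $\theta>0$ such that $|x|\ge3\theta|z|$ on $\Phi_tK$ for all $t$, and we put
\[
\tilde v=v+W\chi(|x|/\langle z\rangle),
\]
with $\chi$ smooth, equal to $0$ below $\theta/2$ and to $1$ above $\theta$. Then $\tilde v(t)\in\Gamma^0$.

Let $\tilde U(t,t')$ be the propagator of $H_0+\tilde v(t)^w$. The operator $P(t)=e^{itH_0}\tilde U(t,0)$ solves $i\dot P=y(t)^wP$, where $y(t,z)=\tilde v(t,\Phi_tz)$. Solve this equation for the symbol order by order, starting from $\exp(-i\int_0^ty)$, and sum asymptotically. By Duhamel's formula the remaining error maps $\mathcal S'$ to $\mathcal S$. Hence $P(t)$ has a symbol in $\Gamma^0$. In particular $\tilde U=\tilde U(2\pi,0)=P(2\pi)$ is a unitary operator whose symbol is $e^{-2\pi ih}$ modulo $\Gamma^{-\delta}$ in a conic neighbourhood of $K$.

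With $\tilde U$ in place of $U$, both assertions follow by truncating the product expansion at an order below $-2n$. For (2), expand
\[
b^w-\tilde Ub^w\tilde U^*=[b^w,\tilde U]\tilde U^*
\]
and take the real part. Every term contains a derivative of $b$, and the leading one is $-i\{b,e^{-2\pi ih}\}e^{2\pi ih}=2\pi\{h,b\}$.

It remains to prove $(U-\tilde U)b^w\equiv0$; by taking adjoints this also gives $Ub^wU^*\equiv\tilde Ub^w\tilde U^*$ for real $b$. We have
\[
(U-\tilde U)b^w=-i\int_0^{2\pi}U(2\pi,t)\big(V(t)-\tilde v(t)^w\big)\,b_t^w\,e^{-itH_0}\,dt ,
\]
where $b_t^w=e^{-itH_0}P(t)b^we^{itH_0}$. Up to a Schwartz function, $b_t$ is supported in $\Phi_tK$. The symbol of $V(t)-\tilde v(t)^w$ has bounded derivatives and is supported in $|x|\le\theta\langle z\rangle$. Large points $z,z'$ of these two supports satisfy $|z-z'|\ge c(|z|+|z'|)$. Integration by parts in the composition formula therefore shows that the product has a Schwartz symbol, with bounds uniform in $t$ and continuous in $b$. \qed

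\begin{proposition}\label{loc}
Let $I$ be a proper closed arc, and suppose that $e^{-2\pi ih}$ takes no value in $I$ on $K$. Then $E(I)b^w\equiv0$ and $b^wE(I)\equiv0$ for all $b\in\Gamma_K^0$.
\end{proposition}

\noindent{\bf Proof}. Let $\zeta$ vary in a small complex neighbourhood of $I$. Divide $b$ by $\zeta-e^{-2\pi ih}$, apply Proposition \ref{symb}(1), and repeat with the remainder. After finitely many steps we obtain
\[
b^w=(\zeta-U)b_\zeta^w+T_\zeta ,
\]
with $b_\zeta\in\Gamma^0_K$ holomorphic in $\zeta$ and $T_\zeta$ continuous in trace norm. Let $U_I$ be the restriction of $U$ to the range of $E(I)$. Integrating over a contour around $I$,
\[
2\pi i\,E(I)b^w=\oint(\zeta-U_I)^{-1}E(I)b^w\,d\zeta=\oint(\zeta-U_I)^{-1}E(I)T_\zeta\,d\zeta\equiv0 .
\]
The second assertion follows by taking adjoints. \qed

The next statement replaces the Mourre estimate.

\begin{proposition}\label{trace}
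Let $U$ be any unitary operator on a separable Hilbert space, and let $B,C$ be bounded operators with $B-UBU^*\equiv C^*C$. If the absolutely continuous part of $U$ has finite multiplicity, possibly zero, then $C$ is Hilbert--Schmidt.
\end{proposition}

\noindent{\bf Proof}. Put $T=B-UBU^*-C^*C$. Let $\mathcal K$ be the reducing subspace generated by vectors $u_1,\dots,u_m$ whose spectral measures are carried by a compact set $\Delta$. Cover $\Delta$ by finitely many disjoint arcs $I_j$. Let $R_j$ be the orthogonal projection onto the span of $E(I_j)u_1,\dots,E(I_j)u_m$, and let $R=\sum_jR_j$.

On the range of $E(I_j)$ the operator $U$ differs from a unimodular constant by at most $|I_j|$. So $\|R_j-U^*R_jU\|_{\rm tr}\le2m|I_j|$, and
\[
\|CR\|_{HS}^2=\tr B(R-U^*RU)-\tr RT\le2m\|B\|\sum_j|I_j|+\|T\|_{\rm tr} .
\]
Choose covers with $\max|I_j|\to0$ and $\sum|I_j|\to|\Delta|$. The distance from $U^lu_k$ to the range of $R$ is at most $|l|\,\|u_k\|\max|I_j|$, so $R$ converges strongly to the projection $P_{\mathcal K}$ onto $\mathcal K$. By Fatou's lemma,
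\[
\|CP_{\mathcal K}\|^2_{HS}\le2m\|B\|\,|\Delta|+\|T\|_{\rm tr} .
\]
The singular subspace is the closure of an increasing union of such subspaces with $|\Delta|=0$. Hence $C$ is Hilbert--Schmidt on it. The absolutely continuous subspace is itself of the form $\mathcal K$, by hypothesis. \qed

\noindent{\bf Proof of Theorem \ref{trap}}. Shrink $\mathcal O$ around $\mathcal T$ and take $0<\eta<1/4$ small. By compactness of $\mathcal T$, the cone
\[
K=\{z\in\mathcal O:\ |h-\lambda|\le3\eta,\ g\ge-\eta\}
\]
is then closed in $\R^{2n}\setminus\{0\}$, and $\kappa=2\pi\{h,g\}$ is positive near the collar $\mathcal C=\{z\in K:|g|\le\eta\}$. Note that $\kappa$ is homogeneous of degree $-2$.

The vector field $b\mapsto2\pi\{h,b\}/\kappa$ commutes with dilations, preserves $h$, and increases $g$ at unit speed. Its flow gives coordinates $(g,y)$ on $\mathcal C$, with $y$ in the conic section $\{g=0\}$, in which
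\[
2\pi\{h,b\}=\kappa\,\pa_gb .
\]
This change of coordinates is homogeneous, so it preserves the symbol classes.

Take a real $\psi\in C_0^\infty(-\eta,\eta)$ with $\int\psi^2=1$. Take a real $\chi\in C_0^\infty(\lambda-3\eta,\lambda+3\eta)$ equal to $1$ near $[\lambda-2\eta,\lambda+2\eta]$. Define, on $K$ and by zero elsewhere,
\[
b_0=\chi(h)\int_{-\infty}^g\psi^2,\qquad c_0=\chi(h)\sqrt\kappa\,\psi(g).
\]
Put $\mathcal C'=\mathcal C\cap\{|h-\lambda|\le2\eta\}$. We claim that for each $N\ge1$ there are real symbols $b\in\Gamma_K^0$ and $c\in\Gamma^{-1}_{\mathcal C}$, with $c-c_0\in\Gamma^{-1-\delta}$, such that
\begin{equation}\label{ind}
b^w-Ub^wU^*-(c^w)^2\equiv r_N^w+r^w .
\end{equation}
Here $r_N\in\Gamma_{\mathcal C'}^{-2-N\delta}$ is real, and $r\in\Gamma_K^{-2}$ is supported in $|h-\lambda|\ge\eta$.

For $N=1$ take $b=b_0$ and $c=c_0$. In the part of $K$ where $|h-\lambda|\le2\eta$ we have $2\pi\{h,b_0\}=c_0^2$, and $b_0$ is locally constant outside $\mathcal C$. So \eqref{ind} follows from Proposition \ref{symb}(2), after splitting the error with a cutoff in $h$.

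Given \eqref{ind}, define
\begin{gather*}
\gamma(y)=\frac12\int_{-\eta}^{\eta}\frac{r_N}{\kappa}\,dg,\qquad c_N=\sqrt\kappa\,\psi(g)\gamma(y),\\
b_N=\int_{-\eta}^g\Big(2\psi^2\gamma-\frac{r_N}{\kappa}\Big)dg' .
\end{gather*}
The choice of $\gamma$ makes $b_N$ vanish for $g\ge\eta$. Hence $b_N\in\Gamma_{\mathcal C'}^{-N\delta}$ and $c_N\in\Gamma_{\mathcal C'}^{-1-N\delta}$. Moreover
\[
r_N+2\pi\{h,b_N\}-2c_0c_N=0 .
\]
By Proposition \ref{symb}(2) and the product expansion, $b+b_N$ and $c+c_N$ satisfy \eqref{ind} with $N+1$ in place of $N$. This proves the claim. We fix $N$ with $N\delta>2n$, so that $r_N^w\equiv0$.

Let $0<\eta'<\eta$, $I=\{e^{-2\pi i\mu}:|\mu-\lambda|\le\eta'\}$ and $E=E(I)$. Proposition \ref{loc} gives $Er^w\equiv0$. So on the range of $E$ the operators $B=Eb^wE$ and $C=c^wE$ satisfy $B-UBU^*\equiv C^*C$. By Proposition \ref{trace}, it is enough to show that $C$ is not Hilbert--Schmidt.

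Let $k=\chi_1(h)\psi(g)$ on $K$, where $\chi_1$ is supported within $\eta'/2$ of $\lambda$ and $\chi_1(\lambda)=1$. Then $k^wc^w\equiv d^w$, with $\supp d\subset\supp k$ and $d-kc_0\in\Gamma^{-1-\delta}$. The function $kc_0$ is homogeneous of degree $-1$. It is not identically zero, because $g$ vanishes somewhere on $\mathcal T$. Hence $d\notin L^2(\R^{2n})$, and $d^w$ is not Hilbert--Schmidt.

Proposition \ref{loc}, applied to the closure of the complement of $I$, gives $d^w(1-E)\equiv0$. Thus $k^wC\equiv d^w$, and $C$ is not Hilbert--Schmidt. Since $\eta'$ is arbitrarily small, the theorem follows. \qed

\noindent{\bf Proof of Theorem \ref{extremum}}. Let $z_0\in S\cap\Omega$ be a nondegenerate local maximum. For a minimum, reverse the sign of the function $a$ below and use levels above $h(z_0)$.

\medskip\noindent{\it The escape function.} By homogeneity, $Q=-\frac12h''(z_0)$ is a nonnegative quadratic form on $\R^{2n}$ with kernel $\R z_0$. The symplectic orthogonal of $z_0$ is a hyperplane containing $z_0$. Choose $z_1$ outside this hyperplane and $Q$-orthogonal to it. Write
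\[
z=qz_0+pz_1+w ,
\]
with $w$ symplectically orthogonal to $z_0$ and $z_1$, and normalize $z_1$ so that $\{p,q\}=1$. Near the ray through $z_0$,
\[
h=h(z_0)-\frac{Q(pz_1)+Q(w)}{q^2}+O(\varrho^3),\qquad\varrho=\frac{|p|+|w|}{q}.
\]
Put $a=-qp$. Euler's identity $(q\pa_q+p\pa_p+w\cdot\pa_w)h=0$ gives
\begin{equation}\label{escape}
\{h,a\}=-2p\,\pa_ph-w\cdot\pa_wh=\frac{4Q(pz_1)+2Q(w)}{q^2}+O(\varrho^3).
\end{equation}
Therefore $\{h,a\}>0$ in a conic neighbourhood $\mathcal O\subset\Omega$ of $z_0$, except on the ray itself.

For $\lambda$ slightly below $h(z_0)$, the set $\{h=\lambda\}\cap\mathcal O\cap S$ is a small sphere around $z_0$. The function $g=a/|z|^2$ takes both signs on it, and also vanishes on it because $n\ge2$. Where $g=0$ we have $\{h,g\}=\{h,a\}/|z|^2>0$. So all these levels contain a trap, and Theorem \ref{trap} gives (a).

\medskip\noindent{\it The lower bound.} Fix a compact interval $J$ of such levels and let $K=\{z\in\mathcal O:h\in J\}$. Fix $z_*\in K$ with $g(z_*)>0$ and $h(z_*)$ interior to $J$. Choose $\theta,\eta>0$ so small that $g(z_*)>2\eta$ and
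\[
\pi\{h,a\}\ge\theta\ \text{ on }K,\qquad \{h,g\}>0\ \text{ on }K\cap\{|g|\le2\eta\}.
\]
Let $0\le\chi\in C_0^\infty(J)$ equal $1$ near $h(z_*)$. Let $\beta$ be smooth and nondecreasing, equal to $0$ below $1$ and to $1$ above $2$. For large $\rho$ define, on $K$ and by zero elsewhere,
\[
b_\rho=\chi(h)\,\beta(g/\eta)\,\beta(a/\rho).
\]
On its support $a$ is comparable to $|z|^2$, and $|z|^2\ge c\rho$. Consequently $\rho^{s/2}b_\rho$ is bounded in $\Gamma_K^s$ for each $s\ge0$, and $\rho^2\pa_\rho^2b_\rho$ is bounded in $\Gamma^0$.

The symbol $d_\rho=\theta\,\pa_\rho b_\rho+2\pi\{h,b_\rho\}$ equals
\[
\chi(h)\Big[\frac{2\pi}\eta\{h,g\}\,\beta'(g/\eta)\beta(a/\rho)
+\frac1\rho\,\beta(g/\eta)\beta'(a/\rho)\Big(2\pi\{h,a\}-\frac{\theta a}{\rho}\Big)\Big].
\]
It is nonnegative, since $a\le2\rho$ on the support of $\beta'(a/\rho)$. Also $\rho^2d_\rho$ is bounded in $\Gamma^2$, so $d_\rho^w\ge-C\rho^{-2}$.

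Put $\rho_j=\rho_0+\theta j$ and $B_j=b_{\rho_j}^w$. Apply Proposition \ref{symb}(2) with $m=2+\delta$ to the bounded family $\rho^{1+\delta/2}b_\rho$, and use Taylor's formula in $\rho$. This gives, with an error measured in operator norm,
\[
B_{j+1}-UB_jU^*=d_{\rho_j}^w+O(\rho_j^{-1-\delta/2})\ge-C\rho_j^{-1-\delta/2},
\]
where $C$ is independent of $j$ and $\rho_0$. The right side is summable in $j$. Hence the uniformly bounded operators $U^{-j}B_jU^j$ converge weakly to an operator $A$, and
\[
A\ge B_0-C\rho_0^{-\delta/2}.
\]
The expectation of $B_0$ in a coherent state centred at $\tau z_*$ tends to $1$ as $\tau\to\infty$. So $A\ne0$ if $\rho_0$ is large. Let $\mathcal N=\ker A$. For $u\in\mathcal H^s\setminus\mathcal N$,
\[
0<\|Au\|\le\liminf_{j\to\infty}\|B_jU^ju\|\le C\liminf_{j\to\infty}\rho_j^{-s/2}\|U^ju\|_s .
\]
This is the lower bound in (b) at the times $2\pi j$. It extends to all $t\ge1$, because $U(t,t')$ is uniformly bounded on $\mathcal H^s$ for $|t-t'|\le2\pi$.

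\medskip\noindent{\it The upper bound.} Let $H(t)=H_0+V(t)+M$, with $M$ so large that $H(t)\ge1$. The operators $V(t)$ and $\pa_tV(t)$ are bounded on every $\mathcal H^s$. So $\|H(t)^ku\|$ is equivalent to $\|u\|_{2k}$, and along Schwartz solutions
\[
\frac d{dt}\|H(t)^ku(t)\|\le\|(\pa_tH(t)^k)u(t)\|\le C\|u(t)\|_{2k-2}.
\]
Induction on $k$ gives $\|u(t)\|_{2k}\le C\langle t\rangle^k\|u(0)\|_{2k}$. Interpolation gives all $s$. \qed

\noindent{\bf Completion of the proof of Theorem \ref{main}}. Write $x(t)=x\cos t+\xi\sin t$. The average \eqref{h} of the perturbation in (1) is
\[
h_f=h+f\cdot\nabla L,\qquad L(z)=\frac1{2\pi}\int_0^{2\pi}|x(t)|\,dt .
\]
It attains its maximum on $S$. Let $\Omega$ be the set where $x$ and $\xi$ are independent. We check that for almost every $f$ this maximum is nondegenerate and lies in $\Omega$.

\begin{itemize}
\item[(i)] {\it For almost every $f$, all critical points of $h_f$ in $S\cap\Omega$ are nondegenerate.} At $z\in\Omega$, the Hessian of $L$ evaluated on $z'=(x',\xi')$ is
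\[
\frac1{2\pi}\int_0^{2\pi}\frac{|x(t)|^2|x'(t)|^2-(x(t)\cdot x'(t))^2}{|x(t)|^3}\,dt ,
\]
where $x'(t)=x'\cos t+\xi'\sin t$. It vanishes only if $x'(t)$ is parallel to $x(t)$ for all $t$. Taking $t=0,\pi/2,\pi/4$ and using the independence of $x,\xi$, we get $z'\in\R z$. So $\nabla L$ is an immersion of $S\cap\Omega$ into $\R^{2n}$. Therefore $(z,f)\mapsto d(h_f|_S)(z)$ is transversal to the zero section, and Sard's theorem gives the claim.

\item[(ii)] {\it For almost every $f$, the maximum is not attained outside $\Omega$.} A point of $S\setminus\Omega$ has an orbit $x(t)=\omega\cos(t-\varphi)$ with $\omega\in S^{n-1}$. By \eqref{h}, the value of $h$ there is a smooth function $h^0(\omega,\varphi)$. Write
\[
f_1\cos t+f_2\sin t=f'\cos(t-\varphi)+f''\sin(t-\varphi),
\]
so that $f''=\pa_\varphi f'$. The value of $h_f$ at this point is $h^0+\frac2\pi f'\cdot\omega$. Let $\Pi$ be the projection onto $\omega^\perp$. If $h_f$ is maximal at this point, then
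\begin{equation}\label{crit}
\Pi f'=-\frac\pi2\nabla_\omega h^0,\qquad f''\cdot\omega=-\frac\pi2\pa_\varphi h^0 .
\end{equation}

Now open the orbit into the ellipse $\omega\cos s+\varepsilon y\sin s$, where $s=t-\varphi$ and $y\perp\omega$ is a unit vector. For $|\cos s|\ge|\varepsilon|$, the value of $W_\infty$ changes by
\[
\varepsilon\,\frac{\sin s}{|\cos s|}\;y\cdot\nabla W_\infty(t,\pm\omega)+O\Big(\frac{\varepsilon^2}{\cos^2s}\Big),
\]
where $\pm$ is the sign of $\cos s$. The integral of the error term, the remaining times, and $v_\infty$ all contribute $O(\varepsilon)$. Integrate on both sides of $s=\pm\pi/2$, and make the same computation for the added potential. We find that $h_f$ changes by
\[
\frac{\varepsilon\log(1/|\varepsilon|)}{2\pi}\;y\cdot\big(G(\omega,\varphi)+4\Pi f''\big)+O(\varepsilon),
\]
where
\[
G(\omega,\varphi)=\sum_{\sigma,\sigma'=\pm1}\sigma\,\nabla W_\infty(\varphi+\sigma\pi/2,\sigma'\omega)\in\omega^\perp .
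\]
Since $\varepsilon$ may have either sign, maximality forces $\Pi f''=-G/4$. Together with \eqref{crit}, this expresses $f$ as a smooth function of $(\omega,\varphi,f'\cdot\omega)$. These parameters range over a manifold of dimension $n+1<2n$, so the exceptional $f$ form a null set.
\end{itemize}

A nondegenerate local maximum in $S\cap\Omega$ persists under perturbations of $h$ which are $C^2$-small near it. The hypothesis of Theorem \ref{extremum} is therefore open in $f$, in $\mathcal P$ and in $\mathcal Q$. With (i) and (ii), this proves (1). Letting $f\to0$ proves the assertion on $\mathcal P$ in (2).

Finally we prove (3), which contains the assertion on $\mathcal Q$. Let $l$ be a common denominator of the $\nu_j$, and let $\Phi_t$ now be the flow of the anisotropic oscillator. For $W=0$, the proofs above used only the exact conjugation formula for $\Phi_t$ and the periodicity of $e^{-itH_0}$. They therefore apply to $U^l$, with $2\pi$ replaced by $2\pi l$ and $h$ the average over $[0,2\pi l]$.

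This $h$ is invariant under the finite group of rotations generated by $\Phi_{2\pi}$. Let $z_0$ be a maximum point of $h|_S$. Let $k$ be a smooth invariant function on $S$ which, near the orbit of $z_0$ under this group, equals the squared distance to that orbit. Extend $k$ by homogeneity. Then $k(\Phi_{-t}z)$ is $2\pi$-periodic in $t$ and has average $k$. Subtracting $\varepsilon k(\Phi_{-t}z)$, cut off near $z=0$, from $v$ turns $z_0$ into a nondegenerate local maximum for every $\varepsilon>0$.

Thus, on an open dense subset of $\mathcal Q$, property (b) holds and $\sigma_{ac}(U^l)$ contains an arc. The $l$ copies of the closed set $\sigma_{ac}(U)$ rotated by the $l$-th roots of unity then cover an arc. So $\sigma_{ac}(U)$ has an interior point, which is (a). \qed

\end{document}
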